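\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\res}{\mathbin{\llcorner}}

\begin{document}
\title{Non-persistence of complex and special Lagrangian cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the singularities of complex and special Lagrangian cones do not survive perturbation. Unless it is a union of planes, every such cone, with arbitrary singular set and multiplicities, is a limit of area-minimizing currents whose density is everywhere smaller than that of its vertex. For a generic metric on a closed manifold, no area-minimizing cycle has a singular point modeled on such a cone with smooth multiplicity one link, apart from transverse double points in the middle dimension.
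\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be an $n$-dimensional area-minimizing cone in $\R^m$, let $\Sigma$ be its link, and let $\Theta(C)$ be its density at the vertex. We call $C$ regular if $\Sigma$ is smooth and has multiplicity one. Yau and White asked whether the singularities of area-minimizing currents survive a perturbation of the data (see \cite[Problem 5.16]{Br} and \cite{Li}). In codimension one, every minimizing cone is a limit of smooth minimizers (\cite{HS,W}), and this is the starting point of the generic regularity theory (\cite{Sm}). The proofs rest on the maximum principle. In high codimension there is no such principle, and some singularities do persist, for instance certain transverse double points and cones over Veronese embeddings (see \cite{Li} and the references there).

The main source of singular minimizers in high codimension is calibrated geometry (\cite{HL}). Dimler and Lee \cite{DL} began the study of strict stability for calibrated cones, and Dimler \cite{D} has characterized it for the five classical calibrations. Strict stability concerns the bottom of the spectrum of the Jacobi operator. Persistence concerns all of its negative spectrum on $\Sigma$. Indeed, translations make the Morse index of the link of a singular regular cone at least $m$ (\cite{Si}), and Carlotto, Li and Wang \cite{CLW1} proved that only links of index $m$ occur for generic metrics, among minimal submanifolds \emph{all} of whose singularities have regular tangent cones. They show in \cite{CLW2} that this is sharp. Links of index $m$ have been studied in codimension two (\cite{BK,CLW3}). To our knowledge it was not known whether a complex or special Lagrangian cone, other than a union of planes, can persist. Within calibrated geometry some of them do: the special Lagrangian cones that are stable in the sense of Joyce survive deformations of the Calabi--Yau structure (\cite{Jo}), and some special Lagrangian cones have no smooth filling at all (\cite{HP}).

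We prove that these cones do not persist. Let $C$ be a complex or special Lagrangian cone which is not a union of planes. First, with no assumption on its singular set or multiplicities, $C$ is a limit of area-minimizing currents whose density is less than $\Theta(C)$ at every point. Second, if $C$ is regular, then its link has index greater than $m$, and $C$ is the tangent cone at infinity of an entire minimizer whose density is everywhere less than $\Theta(C)$. Third, for a generic metric on a closed manifold, no such regular cone is a tangent cone of any homologically area-minimizing cycle. These statements are Theorems \ref{complex} and \ref{slag}. They hold in every dimension and codimension, whether or not $C$ is strictly stable. They also hold for every centrally symmetric minimizing cone which is not a union of planes, and for the Lawson--Osserman cone. We do not claim that the perturbed minimizers are smooth, and we do not settle the question for general associative, coassociative or Cayley cones.

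The proof has three parts. The second variation of the area of $\Sigma$ has trace zero on a suitable space of linear vector fields, and for our cones these fields are orthogonal to the translations. Taking traces is a device of Simons and Lawson--Simons (\cite{Si,LS}), and central symmetry was used by Perdomo \cite{P} to estimate the index of hypersurfaces. Next, Gromov's bound for the density by the visual area of the boundary (\cite{Gr}, see also \cite{EWW}) turns a negative direction into a drop in density. This needs no regularity of $\Sigma$, and is modeled on the entropy perturbation of Colding and Minicozzi \cite{CM}. Finally, Theorem \ref{generic} extends the generic index bound of \cite{CLW1} to minimizers whose other singularities are arbitrary. There we use conformal changes of the metric, as Smale \cite{Sm} and Cheng \cite{Ch} did for hypersurfaces.

\section{Preliminaries}

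\subsection{Definitions}
Throughout, $2\le n<m$ and all currents are locally integral. We refer to \cite{F,S2} for the basic theory. For an area-minimizing $n$-current $T$ we write
$$
\Theta(T,p,s):=\frac{\|T\|(\overline{B}_s(p))}{\omega_ns^n},\qquad \Theta(T,p)=\Theta(T,p,0):=\lim_{s\to0}\Theta(T,p,s).
$$
Minimizers with bounded mass subconverge, as currents and as varifolds, to a minimizer. The density is upper semicontinuous under this convergence, and by Allard's theorem the convergence is smooth near points where the limit has density one. The same is true when the ambient metrics converge smoothly.

By Almgren's theorem \cite{Alm}, the interior singular set of $T$ has dimension at most $n-2$. Hence, if $\partial T=0$, the restriction of $T$ to a component of its regular set has no boundary (\cite[4.1.20]{F}). In $\R^m$ the regular set is real analytic.

A \emph{minimizing cone} is a nonzero, dilation invariant, area-minimizing current $C$ in $\R^m$ with $\partial C=0$. Its link is $\Sigma:=\partial(C\res B_1)$. A \emph{regular cone} is the multiplicity one cone over a smooth closed embedded minimal submanifold $\Sigma\subset\mathbb{S}^{m-1}$, possibly disconnected. In this section $C$ is a cone of either kind. Integrals over $\Sigma$ are taken with multiplicity, so that $\int_\Sigma 1=n\omega_n\Theta(C)$. Superscripts $\top$ and $\perp$ denote projection onto $T_xC$ and onto its orthogonal complement. Since $\Sigma$ is stationary in the sphere,
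\begin{equation}\label{stationary}
\int_\Sigma \dv_\Sigma Y=(n-1)\int_\Sigma Y\cdot x\qquad\text{for all }Y\in C^\infty(\mathbb{S}^{m-1};\R^m).
\end{equation}

We call $C$ \emph{flat} if its support is a finite union of planes. The \emph{spine} of $C$ is the subspace
$$
\{a\in\R^m: a^\perp=0\text{ a.e. on }\Sigma\}=\{p\in\R^m:\Theta(C,p)=\Theta(C)\}.
$$
A regular cone other than a plane has trivial spine. A minimizing cone with $k$-dimensional spine splits as $C_0\times\R^k$, where $C_0$ is minimizing with trivial spine. The product of any minimizer with $\R^k$ is minimizing.

\subsection{Regular Cones}
Let $C$ be regular, with second fundamental form $A$ and Simons operator $\tilde A$. Its Jacobi operator is
$$
L_C=\Delta^\perp+\tilde A=\partial_r^2+\frac{n-1}{r}\partial_r+\frac1{r^2}L_\Sigma .
$$
Let $\mu_1\le\mu_2\le\cdots$ be the eigenvalues of $-L_\Sigma$. The degrees of the homogeneous Jacobi fields, called the \emph{indicial roots}, are the solutions of $\lambda(\lambda+n-2)=\mu_j$. The Jacobi operator of $\Sigma$ in the sphere is $L_\Sigma+n-1$, which is the action of $L_C$ on sections of degree one. We write
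$$
\ind(C):=\#\{j:\mu_j<n-1\}
$$
for the Morse index of $\Sigma$.

An \emph{$\eta$-graph} over $C$ is the multiplicity one graph of a normal section $v$ with $\sum_{j=0}^3|x|^{j-1}|\nabla^jv|\le\eta$. Fix a metric $d$ inducing varifold convergence in $B_4$. We need the following quantitative form of Simon's uniqueness theorem.

\begin{theorem}[\cite{S1}; \cite{E}, Theorem 6.3; \cite{CLW1}, in any codimension]\label{simon}
Let $C$ be a regular cone and let $\eta>0$. There is $\delta=\delta(C,\eta)>0$ with the following property. Let $g$ be a metric on $B_4$, given in normal coordinates at $0$, with $\|g-g_{\mathrm{euc}}\|_{C^4}\le\delta$. Let $V$ be a $g$-stationary integral varifold with $d(V,C)\le\delta$.
\begin{enumerate}
\item If $\Theta(V,0)\ge\Theta(C)-\delta$, then $V$ is an $\eta$-graph over $C$ in $B_1\setminus\{0\}$. It has a unique tangent cone at $0$, which is regular and has density $\Theta(C)$.
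\item If $g=g_{\mathrm{euc}}$ and $\Theta(V,0,s)\ge\Theta(C)-\delta$ for some $s\in(0,\frac1{16})$, then $V$ is an $\eta$-graph over $C$ in $B_1\setminus B_{2s}$.
\end{enumerate}
\end{theorem}

The equality of the densities in (1) comes from the \L ojasiewicz--Simon inequality, by which minimal submanifolds near $\Sigma$ have the same area as $\Sigma$.

\subsection{Instability Modulo Translations}
Extend each $X\in C^\infty(\mathbb{S}^{m-1};\R^m)$ to be homogeneous of degree one. Let $e_1,\dots,e_n$ be an orthonormal basis of $T_xC$, and set $D_i:=D_{e_i}$ and $\dv X:=\sum_ie_i\cdot D_iX=\dv_\Sigma X+X\cdot x$. If $x+X$ does not vanish, define
$$
\mathcal A(X):=\int_\Sigma\frac{|(e_1+D_1X)\wedge\cdots\wedge(e_n+D_nX)|}{|x+X|^n}.
$$
This is the area, counted with multiplicity, of the image of $\Sigma$ under $x\mapsto(x+X)/|x+X|$. By \eqref{stationary}, the derivative of $\mathcal A(tX)$ at $t=0$ is $\int_\Sigma(\dv X-nX\cdot x)=0$. Expanding to second order, we find that the second derivative is
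\begin{equation}\label{Q}
\begin{split}
Q(X,X):=\int_\Sigma\Big(&(\dv X-nX\cdot x)^2+2n(X\cdot x)^2-n|X|^2\\
&+\sum_i|(D_iX)^\perp|^2-\sum_{i,j}(e_j\cdot D_iX)(e_i\cdot D_jX)\Big).
\end{split}
\end{equation}
No smoothness of $\Sigma$ is needed here. If $Y$ vanishes near the singular set of $\Sigma$, the usual second variation formula gives
\begin{equation}\label{QL}
Q(X,Y)=-\int_\Sigma L_C(X^\perp)\cdot Y .
\end{equation}

\begin{lemma}\label{translation}
If $a\in\R^m$ is regarded as a constant field on the sphere, then
$$
Q(X,a)=-(n-1)\int_\Sigma X\cdot a^\perp .
$$
\end{lemma}

\begin{proof}
Put $s:=X\cdot x$ and $\ell:=a\cdot x$. The extension of $a$ is $|x|a$, whose derivative along $e_i$ is $(e_i\cdot x)a$. Polarizing \eqref{Q},
$$
Q(X,a)=\int_\Sigma\Big(-(n-1)\ell(\dv X-ns)+2ns\ell-nX\cdot a+X\cdot a^\perp-x\cdot D_{a^\top}X\Big).
$$
We have $\nabla^\Sigma\ell=a^\top-\ell x$ and $x\cdot D_{a^\top}X=\nabla^\Sigma s\cdot a+2s\ell-X\cdot a^\top$. So \eqref{stationary}, applied to $\ell X$ and to $sa$, gives
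\begin{align*}
\int_\Sigma\ell(\dv X-ns)&=\int_\Sigma(s\ell-X\cdot a^\top),\\
\int_\Sigma x\cdot D_{a^\top}X&=\int_\Sigma\big((n+1)s\ell-X\cdot a^\top\big).
\end{align*}
After substitution the terms in $s\ell$ cancel. What remains is the integral of $nX\cdot a^\top-nX\cdot a+X\cdot a^\perp=-(n-1)X\cdot a^\perp$.
\end{proof}

\begin{definition}
A field $X$ is \emph{balanced} if $\int_\Sigma X^\perp=0$. We say that $\Sigma$ is \emph{unstable modulo translations} if $Q(X,X)<0$ for some balanced $X$.
\end{definition}

For such an $X$, Lemma \ref{translation} gives
\begin{equation}\label{hessian}
Q(tX-a,tX-a)=t^2Q(X,X)-(n-1)\int_\Sigma|a^\perp|^2 .
\end{equation}
If the spine is trivial, this form is negative definite in $(t,a)\in\R\times\R^m$. In particular, $\ind(C)>m$ if $C$ is also regular. Note that instability modulo translations is preserved when $\R^m$ is included in a larger Euclidean space.

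We will test $Q$ on linear fields. For a symmetric matrix $P$, let $P_T:T_xC\to T_xC$ and $P_N:T_xC\to(T_xC)^\perp$ be the two blocks of $P|_{T_xC}$. Then $Q(Px,Px)=\int_\Sigma q_x(P)$, where
\begin{equation}\label{linear}
q_x(P):=(\tr P_T-nPx\cdot x)^2+2n(Px\cdot x)^2-n|Px|^2+|P_N|^2-|P_T|^2 .
\end{equation}

\begin{proposition}\label{trace}
Let $\mathcal P$ be a linear space of symmetric matrices, with an inner product, such that:
\begin{enumerate}
\item $Px$ is balanced for each $P\in\mathcal P$;
\item at each regular point $x$ of $\Sigma$, the form $q_x$ has trace zero on $\mathcal P$;
\item at each regular point $x$ of $\Sigma$, every symmetric endomorphism of $T_xC$ equals $P_T$ for some $P\in\mathcal P$.
\end{enumerate}
Then either $C$ is flat or $\Sigma$ is unstable modulo translations.
\end{proposition}

\begin{proof}
Suppose that $Q\ge0$ on balanced fields. By (1) and (2), $P\mapsto Q(Px,Px)$ is a nonnegative form of trace zero, so it vanishes. The Cauchy--Schwarz inequality then gives $Q(Px,Y)=0$ for every balanced $Y$, and Lemma \ref{translation} gives $Q(Px,a)=0$ for every constant $a$.

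Every field is the sum of a balanced field and a constant. Indeed, the symmetric map $a\mapsto\int_\Sigma a^\perp$ has the spine as its kernel, so its image is the orthogonal complement of the spine, and this contains $\int_\Sigma Y^\perp$ for every $Y$. Hence $Q(Px,Y)=0$ for all $Y$. By \eqref{QL}, $V:=(Px)^\perp$ is a Jacobi field on the regular set of $C$.

We have $\nabla^\perp_{e_i}V=(Pe_i)^\perp-A(e_i,(Px)^\top)$. Differentiating again, and using minimality and the Codazzi equation, we obtain
$$
0=L_CV=-2\sum_{i,j}(Pe_i\cdot e_j)A(e_i,e_j).
$$
By (3), $A=0$. Each component of the regular set is therefore an open subset of a plane through the origin, with relative boundary in the singular set. The singular set has dimension at most $n-2$ and cannot disconnect the plane, so the component is dense in it. There are at most $\Theta(C)$ such planes, and $C$ is flat.
\end{proof}

\section{Perturbing the Boundary}

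In this section $C$ is a minimizing cone, not necessarily regular. We begin with two lemmas. The first is Gromov's density bound \cite{Gr}, in a form which allows a singular boundary.

\begin{lemma}\label{visual}
Let $T$ be a compactly supported minimizer with $\partial T=(\mathrm{id}+X)_\#\Sigma$. If $|p|+\sup|X|<1$, then $n\omega_n\Theta(T,p)\le\mathcal A(X-p)$.
\end{lemma}

\begin{proof}
Let $Z$ be a smooth vector field. Push $T$ along the flow of $-Z$, and restore the boundary by adding the cylinder swept out by $\partial T$. Comparing masses to first order gives
$$
\int\dv_TZ\,d\|T\|\le\int|Z\wedge\xi|\,d\|\partial T\|,
$$
where $\xi$ orients $\partial T$. Let $Z$ approximate $(y-p)/\max(|y-p|,s)^n$. The tangential divergence of this field is $ns^{-n}$ in $B_s(p)$ and is nonnegative outside. For almost every small $s$ we get
$$
n\omega_n\Theta(T,p,s)\le\int\frac{|(y-p)\wedge\xi|}{|y-p|^n}\,d\|\partial T\|(y)\le\mathcal A(X-p),
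$$
by the area formula.
\end{proof}

\begin{lemma}\label{unique}
The only compactly supported minimizer with boundary $\Sigma$ is $C\res B_1$.
\end{lemma}

\begin{proof}
Let $T$ be such a minimizer. It is supported in $\overline B_1$, and $T':=T+C\res(\R^m\setminus B_1)$ is a minimizer without boundary. A bounded component of the regular set of $T'$ would be a cycle, and deleting it would reduce the mass. So every component meets $\R^m\setminus\overline B_1$, where $T'=C$. By analyticity $x^\perp=0$ on every component. Thus $T'$ is a cone, and $T'=C$.
\end{proof}

\begin{theorem}\label{boundary}
Suppose that $C$ has trivial spine, and that $X$ is balanced with $Q(X,X)<0$. Let $T_t$ be any compactly supported minimizer with boundary $(\mathrm{id}+tX)_\#\Sigma$. Then $T_t\to C\res B_1$ as $t\to0$. For each $\rho<1$ and all sufficiently small $t\ne0$,
$$
\Theta(T_t,p)<\Theta(C)\qquad\text{for all }p\in\overline B_\rho .
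$$
\end{theorem}

\begin{proof}
The convergence follows from compactness and Lemma \ref{unique}. The smooth function $(t,p)\mapsto\mathcal A(tX-p)$ has a critical point at the origin, with value $n\omega_n\Theta(C)$. Its Hessian \eqref{hessian} is negative definite. So there is $\sigma>0$ such that $\mathcal A(tX-p)<n\omega_n\Theta(C)$ whenever $0<|t|\le\sigma$ and $|p|\le\sigma$. Lemma \ref{visual} now gives the inequality for $|p|\le\sigma$. On the compact set $\sigma\le|p|\le\rho$ we have $\Theta(C,p)<\Theta(C)$, because the spine is trivial. There the inequality follows from upper semicontinuity.
\end{proof}

For regular cones, a blow-up produces an analogue of a Hardt--Simon leaf.

\begin{corollary}\label{leaf}
If, in addition, $C$ is regular, then there is a minimizer $T$ in $\R^m$ without boundary, whose tangent cone at infinity is $C$, and with $\sup_p\Theta(T,p)<\Theta(C)$.
\end{corollary}

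\begin{proof}
Write $\Theta:=\Theta(C)$. After rescaling, Theorem \ref{boundary} gives minimizers $T_j\to C$ in $B_8$, all of whose densities are less than $\Theta$. Fix $\eta_0$ so small that every regular cone which is an $\eta_0$-graph over $C$ has density $\Theta$. Fix a positive $\delta\le\delta(C,\eta_0)$ with $\delta<\Theta-1$, and put
$$
\theta_j(s):=\max_{|p|\le1}\Theta(T_j,p,s).
$$
This is nondecreasing in $s$, and it tends to $\theta_j(0)$ as $s\to0$.

If $|p_j|\le 1$, $s_j\to0$ and $\Theta(T_j,p_j,s_j)\ge\Theta-\delta$, then $p_j\to0$, since $C$ has density at most one away from the origin. Hence Theorem \ref{simon}(1) shows that $\theta_j(0)<\Theta-\delta$ for large $j$. The numbers $s_j:=\sup\{s\le1:\theta_j(s)<\Theta-\delta\}$ are therefore positive, and they tend to zero because $T_j\to C$. Choose $p_j$ with $\Theta(T_j,p_j,2s_j)\ge\Theta-\delta$, and let $T$ be a subsequential limit of $(T_j-p_j)/s_j$. All densities of $T$ are at most $\Theta-\delta$.

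By Theorem \ref{simon}(2), $T$ is an $\eta_0$-graph over $C$ outside $B_4$. So its density at infinity is $\Theta$. Given $\eta>0$, choose $R$ with $\Theta(T,0,R)>\Theta-\delta(C,\eta)$ and $\|T\|(\partial B_R)=0$. Applying Theorem \ref{simon}(2) to $T_j-p_j$ with $s=Rs_j$, we see that $T$ is an $\eta$-graph over $C$ outside $B_{2R}$.
\end{proof}

\section{Perturbing the Metric}

Let $M$ be a closed smooth $m$-manifold and let $3\le n<m$. The space of metrics on $M$ carries the $C^\infty$ topology. A \emph{$g$-minimizer} is an integral $n$-cycle of least $g$-mass in its integral homology class.

\begin{theorem}\label{generic}
For $g$ in a residual set of metrics, every regular tangent cone $C$ of every $g$-minimizer satisfies $\ind(C)\le m$.
\end{theorem}

Nothing is assumed about the other singularities of the minimizer, so we cannot use a global linear theory. We will work near one point, and control the rest of the minimizer by comparing masses.

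\begin{lemma}\label{baire}
Suppose that Theorem \ref{generic} fails. Then there are a homology class, a metric $g$, a $g$-minimizer $T$ in this class, and a point $p$ at which $T$ has a regular tangent cone $C$ with $\ind(C)>m$, such that:
\begin{enumerate}
\item every $g$-minimizer in the class has mass measure $\|T\|$;
\item there is a closed ball $B$ centered at $p$ such that $T$ is smooth with multiplicity one in $B\setminus\{p\}$, and every metric in some neighborhood $U$ of $g$ has a minimizer in the class with a point of density at least $\Theta(C)$ in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are countably many classes, so the theorem fails for one of them. We consider only minimizers in that class.

Let $\mathcal G$ be the set of metrics all of whose minimizers have the same mass measure. We claim that $\mathcal G$ is residual. For $\psi\in C^\infty(M)$, let $o_\psi(g)$ be the oscillation of $\int\psi\,d\|T\|_g$ over all $g$-minimizers $T$. By compactness $o_\psi$ is upper semicontinuous. The locally Lipschitz function $t\mapsto\min_T\int e^{t\psi}d\|T\|_g$ is differentiable almost everywhere, and $o_\psi(e^{2t\psi/n}g)=0$ wherever it is differentiable. So $\{o_\psi=0\}$ is a dense $G_\delta$. The claim follows by letting $\psi$ range over a countable dense set.

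For each regular cone $K$ with $\ind(K)>m$, fix $\eta$ so small that all regular cones which are $\eta$-graphs over $K$ have index greater than $m$. Put $\delta_K:=\delta(K,\eta)$. Call $p$ a \emph{$(K,r)$-point} of a $g$-minimizer $T$ if $\Theta(T,p)\ge\Theta(K)$, the injectivity radius of $g$ is at least $5r$, and
$$
\|g-g_{\mathrm{euc}}\|_{C^4(B_4)}\le\delta_K,\qquad d(T,K)\le\delta_K
$$
in some normal coordinates at $p$, after rescaling by $1/r$. These conditions pass to limits of $(g,T,p)$. Hence the set $F(K,r)$ of metrics having a minimizer with a $(K,r)$-point is closed. By Theorem \ref{simon}, the tangent cone at a $(K,r)$-point $p$ is regular, with density $\Theta(K)>1$ and index greater than $m$, and $T$ is smooth with multiplicity one in $B_r(p)\setminus\{p\}$. In particular, distinct $(K,r)$-points are at least $r$ apart.

The regular cones of index greater than $m$ form a separable metric space under $d$. It is therefore covered by countably many of the open sets
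$$
\{C:d(C,K)<\delta_K,\ |\Theta(C)-\Theta(K)|<\delta_K\}.
$$
Each cone in such a set has density $\Theta(K)$, by Theorem \ref{simon}. So every metric violating the conclusion of the theorem lies in one of countably many sets $F(K,r)$ with $r$ rational. One of these closed sets must contain a nonempty open set $U'$.

Choose $g\in U'\cap\mathcal G$ whose minimizer $T$ has the least number $k\ge1$ of $(K,r)$-points, and consider the closed balls of radius $r/4$ about these points. If $g'\in\mathcal G$ is close to $g$, then all $(K,r)$-points of a $g'$-minimizer lie in these balls, by compactness. There are at least $k$ of them and at most one in each ball, so each ball contains one. Since $\mathcal G$ is dense, taking limits shows that every $g'$ close to $g$ has a minimizer with a $(K,r)$-point in each ball. Let $B$ be any one of the balls.
\end{proof}

From now on $g,T,p,C,U$ are as in Lemma \ref{baire}. Fix $\rho$ so small that $\Omega:=\spt T\cap B_\rho(p)\setminus\{p\}$ is smooth up to its boundary $\partial\Omega\subset\partial B_\rho(p)$.

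We first make $T$ quantitatively minimizing near $\Omega$. Choose a smooth $f\ge0$ on $M$ which vanishes on $\spt T$, such that for every compact $E\subset\Omega\cup\partial\Omega$ there is $c_E>0$ with
$$
f\ge c_E\dist(\cdot,\spt T)^2\quad\text{near }E.
$$
To construct $f$, multiply the squared distance by countably many cutoff functions, and add these with rapidly decreasing coefficients. We take $f$ so small that $g_0:=(1+f)^{2/n}g$ lies in $U$. Then $T$ is a $g_0$-minimizer. Every $g_0$-minimizer in the class is a $g$-minimizer, and so has mass measure $\|T\|$.

Let $L$ be the Jacobi operator of $\Omega$ for $g_0$. On the space $\Gamma_c(N\Omega)$ of compactly supported normal sections put $I(v,w):=-\int_\Omega Lv\cdot w$. This form is the second variation for $g$, which is nonnegative, plus the integral of $\nabla^2f(v,w)$. Therefore
\begin{equation}\label{coercive}
I(w,w)\ge 2c_E\int_E|w|^2 .
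\end{equation}

We use normal coordinates $x$ for $g_0$ at $p$. Let $\|v\|_{k,\gamma}$ be the scale invariant weighted $C^{k,1/2}$ norm whose finiteness means $v=O(|x|^\gamma)$ near $p$. Fix $0<\beta'<\beta<1$ such that $C$ has no indicial root in $[\beta',1)$. In the scale invariant sense, the coefficients of $L$ converge at $p$ to those of $L_C$. Since $\beta$ is not an indicial root, for each small $\sigma$ there is a compact $E\subset\Omega$ such that
\begin{equation}\label{weighted}
\|v\|_{2,\beta}\le c\big(\|Lv\|_{0,\beta-2}+\|v\|_{C^{2,1/2}(E)}\big)
\end{equation}
whenever the left side is finite, the weighted norms being taken on $\Omega\cap B_\sigma$ (see \cite{LM}).

For a constant vector $a$, translation by $ta$ changes the metric by $O(t)$, and hence changes the mean curvature of $\Omega$ by $O(t/|x|)$. Thus
\begin{equation}\label{La}
L(a^\perp)=O(|x|^{-1}).
\end{equation}
Call a normal section \emph{tame} if near $p$ it has the form $a^\perp+v$ with $\|v\|_{2,\beta}<\infty$.

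\begin{lemma}\label{solve}
For each $h\in\Gamma_c(N\Omega)$ there is a tame solution of $-Lu=h$ on $\Omega$ such that, for every compact $E\subset\Omega$,
\begin{equation}\label{energy}
c_E\int_E|u|^2\le\int_\Omega h\cdot u .
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ be a smooth function, supported in a thin tube over $\spt h$, which vanishes on $\spt T$ and has normal gradient $h$ along $\Omega$. For small $\epsilon>0$ the metric $g_\epsilon:=(1+f-\epsilon\psi)^{2/n}g$ lies in $U$. So it has a minimizer $T_\epsilon$ and a point $p_\epsilon\in B$ with $\Theta(T_\epsilon,p_\epsilon)\ge\Theta(C)$. As $\epsilon\to0$ we have $T_\epsilon\to T$ as varifolds, and $p_\epsilon\to p$ by upper semicontinuity. Over each compact subset of $\Omega$, the current $T_\epsilon$ is eventually the graph of a normal section $u_\epsilon$, and $u_\epsilon\to0$ smoothly.

The minimizing properties of $T_\epsilon$ and $T$ give
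$$
\int(1+f-\epsilon\psi)\,d\|T_\epsilon\|_g\le\mathbf M_g(T)\le\mathbf M_g(T_\epsilon),
$$
that is, $\int f\,d\|T_\epsilon\|_g\le\epsilon\int\psi\,d\|T_\epsilon\|_g$. For compact $E\subset\Omega$ this implies
$$
(1-o(1))\,c_E\int_E|u_\epsilon|^2\le\epsilon\int_\Omega h\cdot u_\epsilon+o(\epsilon)\|u_\epsilon\|_{L^2(\spt h)} .
$$
Taking $E\supset\spt h$ shows that $u_\epsilon=O(\epsilon)$ in $L^2_{\mathrm{loc}}$. The minimal surface system for $T_\epsilon$ has the form $-L_\epsilon u_\epsilon=\epsilon(h+o(1))$, where $L_\epsilon$ is linear and converges to $L$ smoothly on compact sets. By elliptic estimates, a subsequence of $u_\epsilon/\epsilon$ converges to a solution of $-Lu=h$ satisfying \eqref{energy}.

It remains to show that $u$ is tame. Fix a small $\sigma$ such that $g_\epsilon=g_0$ on $B_{2\sigma}$. Given $\eta>0$, choose a scale at which $T$ and $g_0$ satisfy the hypotheses of Theorem \ref{simon} with $\delta(C,\eta)/2$. For small $\epsilon$, part (1) of that theorem applies at the same scale to $T_\epsilon$, centered at $p_\epsilon$. At larger scales $T_\epsilon\to T$ smoothly. Since $\eta$ is arbitrary, the translate $T_\epsilon-p_\epsilon$ is the graph of a normal section $v_\epsilon$ over all of $\Omega\cap B_\sigma$, and $\|v_\epsilon\|_{2,1}\to0$. In particular $\|v_\epsilon\|_{2,\beta}$ is finite.

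This graph is minimal for the metric $g_0(\cdot+p_\epsilon)$. The change of metric contributes $O(|p_\epsilon|/|x|)$ to its equation, and the nonlinear terms are quadratic. Hence
$$
\|Lv_\epsilon\|_{0,\beta-2}\le c|p_\epsilon|+c\|v_\epsilon\|_{2,1}\|v_\epsilon\|_{2,\beta}.
$$
Moreover, smoothly on compact sets,
\begin{equation}\label{shift}
v_\epsilon=u_\epsilon-p_\epsilon^\perp+o(\epsilon+|p_\epsilon|).
\end{equation}
By \eqref{weighted} we conclude that $\|v_\epsilon\|_{2,\beta}\le c(\epsilon+|p_\epsilon|)$.

Suppose that $|p_\epsilon|/\epsilon\to\infty$ along a subsequence. Dividing \eqref{shift} by $|p_\epsilon|$ then yields a unit vector $a$ with $a^\perp=O(|x|^\beta)$ on $\Omega$. Such a vector lies in the spine of $C$, which is trivial. So we may assume that $p_\epsilon/\epsilon$ converges to some vector $a$, and then $\|u-a^\perp\|_{2,\beta}<\infty$.
\end{proof}

Fix a cutoff function $\zeta$ which equals $1$ on $B_{\rho/2}$ and is supported in $B_{3\rho/4}$. The next lemma is the only place where we use that $\ind(C)>m$.

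\begin{lemma}\label{dual}
There is a solution $\varphi\not\equiv0$ of $L\varphi=0$ on $\Omega$, vanishing on $\partial\Omega$, such that $\int_\Omega\varphi\cdot L(\zeta u)=0$ for every tame $u$.
\end{lemma}

\begin{proof}
Let $L_\gamma$ denote $L$, with Dirichlet condition on $\partial\Omega$, on the Sobolev space with squared norm $\sum_{j\le2}\int_\Omega|x|^{2j-2\gamma-n}|\nabla^jv|^2$. We use three facts from \cite{LM}. If $\gamma$ is not an indicial root, then $L_\gamma$ is Fredholm into the corresponding weighted $L^2$ space. Its cokernel is isomorphic to $\ker L_{2-n-\gamma}$. As $\gamma$ decreases, its Fredholm index increases by the number of indicial roots crossed, counted with multiplicity. (The roots are real, since $C$ is minimizing.)

The interval $(2-n-\beta',\beta')$ contains exactly $2\ind(C)$ roots, and the Fredholm indices at its endpoints are opposite. Hence
$$
\dim\ker L_{2-n-\beta'}\ge\ind(C)>m .
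$$
Elements of this kernel satisfy $|\varphi|+|x||\nabla\varphi|\le c|x|^{2-n-\beta'}$. By \eqref{La}, the integral $\int_\Omega\varphi\cdot L(\zeta a^\perp)$ converges. Its vanishing for all $a\in\R^m$ imposes $m$ linear conditions, which some $\varphi\not\equiv0$ in the kernel satisfies. Finally, suppose that $\|v\|_{2,\beta}<\infty$. By Green's formula, the integral of $\varphi\cdot L(\zeta v)$ over $\Omega\setminus B_s$ is $O(s^{\beta-\beta'})$, and this tends to zero with $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Suppose that the theorem fails. We will show that the field $\varphi$ of Lemma \ref{dual} has finite energy, which forces it to vanish.

Let $\mathcal H$ be the completion of $\Gamma_c(N\Omega)$ with respect to $I$. By \eqref{coercive}, it maps continuously to $L^2_{\mathrm{loc}}$. Let $h$ be smooth and compactly supported in $\Omega':=\Omega\cap B_{\rho/4}$. Write $\|h\|_*$ for the norm of the functional $w\mapsto\int h\cdot w$ on $\mathcal H$, and let $u$ be given by Lemma \ref{solve}. Put $E:=\Omega\cap\{\rho/3\le|x|\le7\rho/8\}$. The constants below are independent of $h$.

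We have $L(\zeta u)=-h+[L,\zeta]u$, and $Lu=0$ on $E$. Lemma \ref{dual}, interior estimates and \eqref{energy} give
\begin{equation}\label{one}
\Big|\int_\Omega\varphi\cdot h\Big|^2=\Big|\int_\Omega\varphi\cdot[L,\zeta]u\Big|^2\le c\int_E|u|^2\le c\int_\Omega h\cdot u .
\end{equation}
Let $\chi_s$ vanish on $B_s$ and equal $1$ outside $B_{2s}$, with $|\nabla\chi_s|\le2/s$. Put $w_s:=\chi_s\zeta u$. For small $s$, integration by parts gives
$$
I(w_s,w_s)=\int_\Omega h\cdot u+\int_\Omega|\nabla(\chi_s\zeta)|^2|u|^2 .
$$
Since $u$ is bounded and $n\ge3$, the contribution of $\nabla\chi_s$ tends to zero. So $\lim_{s\to0}I(w_s,w_s)\le c\int h\cdot u$ by \eqref{energy}. On the other hand,
$$
\int_\Omega h\cdot u=\int_\Omega h\cdot w_s\le\|h\|_*\,I(w_s,w_s)^{1/2}.
$$
It follows that $\int h\cdot u\le c\|h\|_*^2$, and \eqref{one} becomes $|\int\varphi\cdot h|\le c\|h\|_*$.

By the Hahn--Banach and Riesz theorems, some element of $\mathcal H$ agrees with $\varphi$ on $\Omega'$. In other words, there is an $I$-Cauchy sequence $y_j\in\Gamma_c(N\Omega)$ with $y_j\to\varphi$ in $L^2_{\mathrm{loc}}(\Omega')$. Choose smooth functions with $\xi_1^2+\xi_2^2=1$, where $\xi_1=1$ near $p$ and $\spt\xi_1\subset B_{\rho/4}$. The identity
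$$
I(\xi_1w,\xi_1w)+I(\xi_2w,\xi_2w)=I(w,w)+\int_\Omega(|\nabla\xi_1|^2+|\nabla\xi_2|^2)|w|^2
$$
and \eqref{coercive} show that $\xi_1y_j$ is also $I$-Cauchy. The section $(1-\xi_1)\varphi$ vanishes near $p$ and on $\partial\Omega$. It is therefore a $W^{1,2}$ limit of sections in $\Gamma_c(N\Omega)$ which vanish on a fixed neighborhood of $p$.

Adding the two sequences, we get $z_j\in\Gamma_c(N\Omega)$ converging to some $z$ in $\mathcal H$, and to $\varphi$ in $L^2_{\mathrm{loc}}(\Omega)$. For every $w\in\Gamma_c(N\Omega)$,
$$
I(w,z)=-\lim_{j\to\infty}\int_\Omega Lw\cdot z_j=-\int_\Omega Lw\cdot\varphi=0 .
$$
Thus $z=0$, and so $\varphi\equiv0$. This contradicts Lemma \ref{dual}.
\end{proof}

\begin{example}[Flat Cones]\label{flat}
A flat regular cone consists of $k$ planes which meet pairwise only at the origin. It has index $k(m-n)$, and $m\ge2n$ if $k\ge2$. So the only singular flat cone allowed by Theorem \ref{generic} is a pair of transverse planes with $m=2n$. Such double points can in fact persist (see \cite{Li}).
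\end{example}

\section{Complex Cones}

A \emph{complex cone} is a cone calibrated by $\omega^k/k!$, where $\omega$ is the K\"ahler form. Equivalently, it is a sum of homogeneous complex algebraic varieties with positive integer multiplicities. It is minimizing (\cite{HL}), and it is \emph{centrally symmetric}, in the sense that its mass measure is invariant under $x\mapsto-x$. These are the only properties we need. Real algebraic cones of constant multiplicity are centrally symmetric as well.

\begin{lemma}\label{even}
Let $C$ be a minimizing or regular cone. If $C$ is centrally symmetric and not flat, then its link is unstable modulo translations.
\end{lemma}

\begin{proof}
We apply Proposition \ref{trace} to the space of all symmetric matrices, with the inner product $\tr(PP')$. Condition (3) is clear. Since $T_{-x}C=T_xC$, the field $(Px)^\perp$ is odd, and this gives (1).

For (2), choose an orthonormal basis of $\R^m$ with $e_1=x$ and $e_1,\dots,e_n\in T_xC$. Sum over the orthonormal basis of matrices $e_i\otimes e_i$ and $(e_i\otimes e_j+e_j\otimes e_i)/\sqrt2$, $i<j$. We find
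\begin{gather*}
\sum(\tr P_T-nPx\cdot x)^2=n(n-1),\qquad\sum(Px\cdot x)^2=1,\\
\sum|Px|^2=\frac{m+1}2,\qquad\sum|P_N|^2=\frac{n(m-n)}2,\qquad\sum|P_T|^2=\frac{n(n+1)}2 .
\end{gather*}
By \eqref{linear}, the trace of $q_x$ is
\[
n(n-1)+2n-\frac{n(m+1)}2+\frac{n(m-n)}2-\frac{n(n+1)}2=0.\qedhere
\]
\end{proof}

\begin{theorem}\label{complex}
Let $C$ be a complex cone, or more generally a centrally symmetric minimizing cone, in $\R^m$. Suppose that $C$ is not flat.
\begin{enumerate}
\item There are minimizers $T_j$ in $B_1$, without boundary in $B_1$, such that $T_j\to C$ and $\Theta(T_j,p)<\Theta(C)$ for every $p\in B_1$.
\item If $C$ is regular, then $\ind(C)>m$, and $C$ is the tangent cone at infinity of an entire minimizer $T$ with $\sup_p\Theta(T,p)<\Theta(C)$.
\item On each closed $m$-manifold there is a residual set of metrics, independent of $C$, for which no such regular cone is a tangent cone of a homologically area-minimizing cycle.
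\end{enumerate}
\end{theorem}

\begin{proof}
Write $C=C_0\times\R^k$, where $C_0$ has trivial spine. Then $C_0$ is centrally symmetric and not flat. In particular its dimension is at least three. By Lemma \ref{even}, Theorem \ref{boundary} applies to $C_0$. Take $\rho=1/2$ there, dilate the resulting minimizers by $2$, and multiply them by $\R^k$. This proves (1).

If $C$ is regular, its spine is trivial. So (2) follows from \eqref{hessian} and Corollary \ref{leaf}, and (3) follows from (2) and Theorem \ref{generic}.
\end{proof}

For example, a projective hypersurface of complex dimension at least two with ordinary double points is area-minimizing for the Fubini--Study metric. For a generic nearby metric, no minimizer in any homology class has such a point.

\section{Special Lagrangian Cones}

Let $J$ be the complex structure of $\mathbb C^n$. A \emph{special Lagrangian cone} is a cone calibrated by $\operatorname{Re}(e^{-i\theta}dz_1\wedge\cdots\wedge dz_n)$ for some $\theta$. It is minimizing, and it is \emph{Lagrangian}, meaning that $J(T_xC)=(T_xC)^\perp$ at regular points (\cite{HL}). Such a cone need not be centrally symmetric, and then a general linear field need not be balanced. We restrict to Hermitian matrices, for which the trace is again zero.

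\begin{lemma}\label{lagrangian}
Let $C\subset\mathbb C^n$ be a minimizing or regular cone. If $C$ is Lagrangian and not flat, then its link is unstable modulo translations.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the space of Hermitian $n\times n$ matrices, with the inner product $\tr_{\mathbb C}(PP')$. We regard them as the real symmetric matrices which commute with $J$, and check the hypotheses of Proposition \ref{trace}.

The matrix $R:=JP$ is skew-symmetric, and the Lagrangian condition gives $(Px)^\perp=-J\big((Rx)^\top\big)$. For $a\in\mathbb C^n$, the field $Y:=(a\cdot x)Rx$ satisfies $Y\cdot x=0$ and $\dv_\Sigma Y=a\cdot(Rx)^\top$. By \eqref{stationary}, $\int_\Sigma(Rx)^\top=0$. Hence $Px$ is balanced, which is (1).

An orthonormal basis $e_1=x,e_2,\dots,e_n$ of $T_xC$ is a unitary basis of $\mathbb C^n$. In this basis $P=S+iW$, where $S$ is real symmetric and $W$ is real skew-symmetric. Then $P_T=S$ and $|P_N|=|W|$, and the squared norm of $P$ is $|S|^2+|W|^2$. This gives (3). Summing over an orthonormal basis of $\mathcal P$,
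\begin{gather*}
\sum(\tr P_T-nPx\cdot x)^2=n(n-1),\qquad\sum(Px\cdot x)^2=1,\\
\sum|Px|^2=n,\qquad\sum|P_N|^2=\frac{n(n-1)}2,\qquad\sum|P_T|^2=\frac{n(n+1)}2 .
\end{gather*}
So the trace of $q_x$ is $n(n-1)+2n-n^2-n=0$, which is (2).
\end{proof}

\begin{theorem}\label{slag}
Conclusions (1), (2) and (3) of Theorem \ref{complex} hold for every special Lagrangian cone $C\subset\mathbb C^n\subset\R^m$ which is not flat.
\end{theorem}

\begin{proof}
Let $V$ be the spine, and write $C=C_0\times V$. For $a\in V$ the vector $Ja$ is normal to $C$, while $x$ is tangent, so $x\cdot Ja=0$ on $C$. Thus $C_0$ is a Lagrangian minimizing cone in the complex subspace of $\mathbb C^n$ orthogonal to $V\oplus JV$. It has trivial spine and is not flat. The proof of Theorem \ref{complex} now applies, with Lemma \ref{lagrangian} in place of Lemma \ref{even}.
\end{proof}

Together with Example \ref{flat}, the two theorems give the following.

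\begin{corollary}
For a generic metric on a closed $m$-manifold, let $T$ be a homologically area-minimizing cycle of dimension $n\ge3$. Suppose that $T$ has, at a singular point, a regular tangent cone which is congruent to a complex or special Lagrangian cone. Then $m=2n$ and the cone is a pair of transverse planes.
\end{corollary}

Lemmas \ref{even} and \ref{lagrangian} do not require a regular cone to be minimizing. So every closed embedded minimal submanifold of $\mathbb S^{m-1}$ which is centrally symmetric or Legendrian, and is not totally geodesic, has Morse index greater than $m$.

\section{Coassociative Cones}

Theorems \ref{complex} and \ref{slag} cover the associative, coassociative and Cayley cones which are centrally symmetric or special Lagrangian. The best known coassociative cone is neither, but it lies on a quadric. In that case a single linear field suffices.

\begin{lemma}\label{quadric}
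Let $C$ be a minimizing or regular cone contained in $\{Px\cdot x=0\}$, where $P$ is symmetric. If this quadric contains no $n$-dimensional subspace, then the link of $C$ is unstable modulo translations.
\end{lemma}

\begin{proof}
The function $Px\cdot x$ vanishes on $C$, and hence so do its gradient and Laplacian along $C$. Thus $Px$ is normal and $\tr P_T=0$. By \eqref{stationary} we have $\int_\Sigma x=0$, so $Px$ is balanced. Applying \eqref{stationary} to $P^2x$ gives $\int_\Sigma(|P_T|^2+|P_N|^2)=n\int_\Sigma|Px|^2$. Therefore \eqref{linear} reduces to
$$
Q(Px,Px)=-2\int_\Sigma|P_T|^2 .
$$
This is negative, because $P_T=0$ would place $T_xC$ inside the quadric.
\end{proof}

The Lawson--Osserman cone (\cite{LO}) is the graph of the degree one extension of $\frac{\sqrt5}2$ times the Hopf map $\mathbb S^3\to\mathbb S^2$. It is regular, and it is coassociative by \cite{HL}.

\begin{theorem}
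Conclusions (1), (2) and (3) of Theorem \ref{complex} hold for the Lawson--Osserman cone.
\end{theorem}

\begin{proof}
The cone lies on the quadric $\{(x,y)\in\R^4\times\R^3:5|x|^2=4|y|^2\}$. This quadric has signature $(4,3)$, so it contains no four-dimensional subspace. Now argue as for Theorem \ref{complex}, using Lemma \ref{quadric}.
\end{proof}

\end{document}
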